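\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round,authoryear]{natbib}
\usepackage{algorithm,algorithmic,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Select}{\textsc{Select}}

\begin{document}

\title{\bf\Large A Polynomially Sublinear Pseudodeterministic Algorithm for the FIND1 Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The FIND1 problem asks for the position of a one in an $N$-bit string that has at least $N/2$ ones. It is complete for the task of making verifiable randomized search pseudodeterministic, so that independent runs return the same answer. Goldwasser, Impagliazzo, Pitassi and Santhanam proved that its pseudodeterministic query complexity is $\Omega(\sqrt N)$ and conjectured that it is linear. We refute the conjecture by a polynomial factor, with an algorithm that makes $O(N^{1-1/400})$ queries. In our construction, each nonzero block of the input reports lower estimates of the density around it. Outlying reports are cheap to detect and identify a canonical block. When there are none, the reports are consistent enough to prune a ternary recursion. Consequently, every search problem with polylogarithmic randomized query complexity and polylogarithmic verification cost has polynomially sublinear pseudodeterministic query complexity.
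\end{abstract}

\section{Introduction}

A pseudodeterministic algorithm \citep{gat} is a randomized algorithm that returns, with high probability, one canonical solution for each input. Its output is stable in the sense that two runs with independent coins are likely to agree. The notion has been studied for sublinear algorithms \citep{ggr}, streaming \citep{ggmw} and the construction of primes \citep{clors}, and it is closely related to replicability in learning \citep{ilps}. In each setting, one wants to know how much of the advantage of randomization survives the demand for a canonical answer.

In the query model, this question centers on FIND1. The input is a string $x\in\{0,1\}^N$ with at least $N/2$ ones, and the task is to locate one of them. A constant number of random queries suffices, whereas a deterministic algorithm needs about $N/2$. \cite{gips} showed that FIND1 is complete: a pseudodeterministic algorithm for it gives one for every search problem whose solutions are cheap to find with randomness and cheap to verify. Using the sensitivity theorem of \cite{huang}, they proved a lower bound of $\Omega(\sqrt N)$, and they conjectured that $\Omega(N)$ queries are necessary. They also proved a square-root lower bound for finding a falsified clause of a random CNF formula, a problem studied further by \cite{cdm}. For quantum algorithms the complexity of FIND1 is $\Theta(\sqrt N)$ \citep{gips,agl}. For classical algorithms we know of no published upper bound better than linear.

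Results on neighboring problems point toward the conjecture. Approximating the number of ones requires linearly many pseudodeterministic queries \citep{ggr}. \cite{agl} found a problem of constant randomized complexity that requires linearly many pseudodeterministic queries even on a quantum computer. Square-root lower bounds are known for parity queries \citep{gavinsky} and for communication \citep{goos,watson}. In the two linear bounds, however, solutions are expensive to verify.

The natural approach to FIND1 is to estimate the densities of several blocks by sampling, and then to read the first block whose density exceeds a threshold. This fails when many blocks lie near the threshold, because different runs then choose different blocks. The lower bound for approximate counting shows that no cheap density test can be both canonical and always approximately correct.

This paper shows that FIND1 nevertheless has pseudodeterministic query complexity $O(N^{1-1/400})$. We use canonical density tests that are sometimes wrong, and we arrange that their mistakes point to ones of the input. The positions of the ones in a block serve as seeds for the tests. The resulting \emph{reports} of the block can underestimate densities but cannot overestimate them. Only a few seeds can cause a serious underestimate, so all reports that contain one can be found with few queries. If a report contradicts the density promise, or two reports contradict each other, we return the first block responsible. Otherwise, a short rule selects one of three subproblems, and the consistency of the reports lets us apply the rule with at most $5/2$ recursive calls on average.

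\section{Background}

We write $[n]=\{1,\dots,n\}$, and $\|\cdot\|$ denotes the largest absolute entry of a vector or matrix. The cost of an algorithm is the number of input bits that it queries. All other computation is free.

\begin{definition}
A randomized algorithm for a search problem is pseudodeterministic if, for every valid input $x$, there is a solution $f(x)$ that the algorithm returns with probability at least $2/3$.
\end{definition}

\begin{definition}
The valid inputs of {\rm FIND1} are the strings $x\in\{0,1\}^N$ with $\sum_i x_i\ge N/2$. The solutions for $x$ are the indices $i$ with $x_i=1$.
\end{definition}

\subsection{Cell Densities}\label{sec:cells}

Our bounds are asymptotic, so we assume $N\ge 3^{61}$. We fix the parameters
\begin{equation}\label{eq:par}
\begin{gathered}
D=\Big\lfloor \frac{\log_3N}{61}\Big\rfloor,\qquad s=3^{15D},\qquad k=\lceil (5/4)^D\rceil,\qquad J=\lfloor\log_2 s\rfloor+1,\\
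\delta=\frac1{21D},\qquad \Delta=\frac{\delta}{8J},\qquad \eta=\frac{\Delta}{2s}.
\end{gathered}
\end{equation}
Note that $J=O(D)$, that $1/\Delta=O(D^2)$ is an integer, and that $\eta<\delta/2$.

Partition $[N]$ into $s^2$ cells whose sizes differ by at most one, and arrange the cells in an $s\times s$ array. Let $Y_{jz}$ be the fraction of ones in the cell in row $j$ and column $z$. \emph{Reading} an entry of $Y$ costs at most $2N/s^2$ queries. Let $\bar Y_j$ be the mean of row $j$. For a nonempty set $B$ of rows, put
\[
m(B)=\max_{j\in B}\bar Y_j .
\]
On a valid input, $(2N/s^2)\sum_{j,z}Y_{jz}\ge N/2$, and therefore $m([s])\ge1/4$.

Our algorithm begins by sampling $\lceil\eta^{-2}\ln(20s^2)\rceil$ bits from each cell, independently and uniformly. The sample means form the \emph{pilot estimate} $\hat Y$, and we define $\hat m(B)$ from $\hat Y$ as above. By Hoeffding's inequality and a union bound,
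\begin{equation}\label{eq:pilot}
\|\hat Y-Y\|\le\eta
\end{equation}
with probability at least $9/10$. In that case $|\hat m(B)-m(B)|\le\eta$ for every $B$. The pilot estimate costs $O(s^4D^5)$ queries. It will guide the later queries, but it plays no part in the definition of the canonical answer.

\subsection{Samplers}

We need two fixed tables, each indexed by a \emph{seed} $z\in[s]$. The first is an averaging sampler \citep[see][]{zuckerman}, and the second subsamples rows at various rates. Both come from the usual probabilistic argument.

\begin{lemma}\label{lem:tables}
There are maps $\pi_z:[s]\to[s]$ and sets $R_{z,h}\subseteq[s]$, for $z\in[s]$ and integers $0\le h<J$, with the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
\item For every $y\in[0,1]^s$ with mean $\bar y$ and every $n\in[s]$,
\[
\frac1s\sum_{z=1}^s\Big(\frac1n\sum_{i=1}^n y_{\pi_z(i)}-\bar y\Big)^2\le\frac2n .
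\]
\item Let $G\subseteq H\subseteq[s]$, where $2^h\le|G|<2^{h+1}$ and $|H|\le2|G|$. Then all but at most $3s/k$ seeds satisfy
\[
R_{z,h}\cap G\ne\emptyset,\qquad |R_{z,h}\cap H|\le24k,\qquad |R_{z,h}|\le 6ks/2^h .
\]
\end{enumerate}
\end{lemma}

The proofs of this lemma and of Lemmas~\ref{lem:or} and~\ref{lem:test} below are in the supplement at the end of the paper.

\section{Methods}

Our main result is the following.

\begin{theorem}\label{thm:main}
{\rm FIND1} has a pseudodeterministic algorithm that makes $O(N^{1-1/400})$ queries in the worst case.
\end{theorem}

We first introduce two tools and use them to define reports. We then define a canonical block of the input and show how to compute it.

\subsection{An Extension of OR}

Computing the OR of $s$ bits takes $\Omega(s)$ queries. The same holds for deciding whether the maximum of $s$ real numbers exceeds a threshold, even when close approximations to the numbers are known. Our first tool is a different extension of OR to the solid cube, for which approximations do help. Throughout, we compare rational numbers with irrational thresholds in order to avoid ties.

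\begin{lemma}\label{lem:or}
Let $s=3^E$. There is a $\{0,1\}$-valued function $\Phi$ on the rational points of $[0,1]^s$ that equals {\rm OR} on $\{0,1\}^s$ and has the following property. Given $\hat u\in[0,1]^s$ with $\|\hat u-u\|\le1/(2s)$, a randomized procedure computes $\Phi(u)$ without error, using at most $(8/3)^E$ comparisons in expectation. Each comparison asks whether $u_z>\gamma$, for some $z\in[s]$ and some irrational $\gamma\in(0,1)$.
\end{lemma}

\subsection{Seeded Density Tests}

Our second tool measures the failure of seed $z$ to find a row of $B$ with mean above $\alpha$. The value $1$ means failure and the value $0$ means clear success. Intermediate values make the measure continuous.

\begin{lemma}\label{lem:test}
For each seed $z$, nonempty set $B\subseteq[s]$ and rational $\alpha\ge0$, there is a function $v_z(Y;B,\alpha)$ from rational matrices $Y\in[0,1]^{s\times s}$ to rational numbers in $[0,1]$ such that:
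\begin{enumerate}[label={\rm(\alph*)}]
\item if $m(B)\le\alpha$, then $v_z(Y;B,\alpha)=1$ for every seed;
\item if $m(B)\ge\alpha+\delta/2$, then $v_z(Y;B,\alpha)=0$ for all but at most $12s/k$ seeds;
\item $|v_z(Y;B,\alpha)-v_z(Y';B,\alpha)|\le\|Y-Y'\|/\Delta$ for all $Y$ and $Y'$;
\item for irrational $\gamma\in(0,1)$, a deterministic procedure decides whether $v_z(Y;B,\alpha)>\gamma$ by reading $O(k^2sD^7)$ entries of $Y$.
\end{enumerate}
\end{lemma}

The lemma applies to every rational matrix. In particular, it applies to $\hat Y$, with $\hat m$ in place of $m$.

\subsection{Reports and Outliers}

Split the rows into $3^D$ \emph{blocks}, each consisting of $s/3^D$ consecutive rows. Make the blocks the leaves of a complete ternary tree, and identify each node with the set of rows below it. A block is \emph{nonzero} if one of its cells contains a one. A node $A$ of height $d$ is \emph{dense} if
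\[
m(A)>5d\delta .
\]
A dense block is therefore the same as a nonzero block. The root is dense on every valid input, because $5D\delta<1/4$.

Fix a dense node $A$ of height $d\ge1$ with children $A_1,A_2,A_3$, and put $\beta=(5d-4)\delta$. For $c\in\{1,2,3\}$, the \emph{level} of child $c$ is
\[
\lambda_c=\min\{\ell\in\mathbb Z:\ \ell\ge0,\ m(A_c)\le\beta+\ell\delta\}.
\]
A child of positive level is dense. Since $m(A)>\beta+4\delta$, some child has level at least $5$.

For a block $I\subseteq A$, let $e_{I,z}=1$ if $Y_{jz}>0$ for some $j\in I$, and let $e_{I,z}=0$ otherwise. The occupied columns of $I$ will act as its seeds. For $t\in\{0,1,2,3,4\}^3$, define
\begin{equation}\label{eq:g}
V_z(t)=\min_{c:\ t_c\le3}v_z(Y;A_c,\beta+t_c\delta),\qquad
g_I(t)=\Phi\big(e_{I,1}V_1(t),\dots,e_{I,s}V_s(t)\big),
\end{equation}
where an empty minimum equals $1$. Informally, $g_I(t)=1$ says that some seed of $I$ sees no evidence of levels above $t$. We do not claim that $g_I$ is monotone in $t$.

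\begin{definition}
A report of $I$ at $A$ is a minimal element of $\{t:g_I(t)=1\}$ in the coordinatewise order. Two reports $t$ and $t'$ at $A$, of the same block or of different blocks, cross if $t_c\ge t'_c+2$ and $t'_{c'}\ge t_{c'}+2$ for some coordinates $c$ and $c'$. A report is outlying if it has no coordinate equal to $4$, or if it crosses another report.
\end{definition}

All of these notions depend on the input alone.

\begin{lemma}\label{lem:sound}
A block $I\subseteq A$ has a report if and only if it is nonzero. Every report $t$ satisfies $t_c\le\lambda_c$ for $c=1,2,3$.
\end{lemma}

\begin{proof}
If $I$ is zero, then $g_I(t)=\Phi(0)=0$ for every $t$. If $I$ is nonzero, then $g_I(4,4,4)=\Phi(e_{I,1},\dots,e_{I,s})=1$, so a report exists.

Suppose that $g_I(t)=1$ and $t_c>\lambda_c$, and lower $t_c$ to $\lambda_c$. By Lemma~\ref{lem:test}(a), the term of child $c$ in \eqref{eq:g} is absent or equal to $1$, both before and after the change. No $V_z$ changes, so $t$ was not minimal.
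\end{proof}

Next we show that outlying reports are cheap to find. The vectors that the pilot estimate exposes as underestimates form the set
\[
T(A)=\big\{t\in\{0,\dots,4\}^3:\ t_c\le3\text{ and }\hat m(A_c)\ge\beta+t_c\delta+\delta/2\text{ for some }c\big\}.
\]

\begin{lemma}\label{lem:cheap}
Assume \eqref{eq:pilot}. There is a bound $W=O\big((8/3)^{15D}k^2sD^7\big)$ for which the following hold.
\begin{enumerate}[label={\rm(\alph*)}]
\item The values $g_I(t)$, for blocks $I\subseteq A$ and $t\in T(A)$, determine which blocks have an outlying report at $A$.
\item If $t\in T(A)$, then $g_I(t)$ can be computed without error by reading at most $12s^2/(k3^D)+W$ entries in expectation.
\item If all of $I$ has already been read, then any $g_I(t)$ can be computed without error by reading at most $W$ further entries in expectation.
\end{enumerate}
\end{lemma}

\begin{proof}
Every outlying report $t$ has a coordinate $c$ with $t_c\le3$ and $\lambda_c\ge t_c+2$. Indeed, if $t$ has no coordinate equal to $4$, take a child of level at least $5$. If $t$ crosses $t'$, take $c$ with $t'_c\ge t_c+2$, and use $t'_c\le\min\{4,\lambda_c\}$. For this $c$ we have $m(A_c)>\beta+(t_c+1)\delta$, so $t\in T(A)$.

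The set $T(A)$ is closed downward. Hence the values in (a) determine exactly which of its elements are reports of each block. Both members of a crossing pair are outlying, so both lie in $T(A)$. This proves (a).

To compute $g_I(t)$, let $u_z=e_{I,z}V_z(t)$ and $\hat u_z=e_{I,z}\hat V_z(t)$, where $\hat V_z(t)$ is obtained from $\hat Y$ in place of $Y$. By Lemma~\ref{lem:test}(c), $\|\hat u-u\|\le\eta/\Delta=1/(2s)$. In case (c), $\hat u$ is already known. In case (b), Lemma~\ref{lem:test}(b) applied to $\hat Y$ shows that $\hat V_z(t)\ne0$ for at most $12s/k$ seeds. Reading the corresponding columns of $I$, each of which has $s/3^D$ entries, determines $\hat u$.

Now run the procedure of Lemma~\ref{lem:or}. A comparison $u_z>\gamma$ is answered by reading column $z$ of $I$ and applying Lemma~\ref{lem:test}(d) at most three times. It therefore costs $O(k^2sD^7)$ entries, which gives the bound $W$.
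\end{proof}

\subsection{The Canonical Block}

We assign a nonzero block $F(A)\subseteq A$ to every dense node $A$, by induction on height. If $A$ is a block, then $F(A)=A$. If some block has an outlying report at $A$, then $F(A)$ is the first such block. It is nonzero by Lemma~\ref{lem:sound}.

For the rest of this subsection, suppose that no report at $A$ is outlying. Thus every report has a coordinate equal to $4$, and no two reports cross. For each $c\in\{1,2\}$ such that $A_c$ is dense, let $t^c$ be the lexicographically first report at $A$ of the block $F(A_c)$. We say that such a child $c$
\begin{itemize}
\item \emph{claims} if $t^c_c\ge3$ and $t^c_3=0$;
\item \emph{defers} if $t^c_c\ge1$ and $t^c_3\ge1$;
\item is \emph{decisive} if it defers or if $\max\{t^c_1,t^c_2\}\le1$.
\end{itemize}
A child that is not dense has none of these properties. By Lemma~\ref{lem:sound}, a child of level $0$ neither claims nor defers.

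\begin{definition}\label{def:rule}
If some child claims and no child defers, the selected child is the first one that claims. Otherwise the selected child is $3$. We set $F(A)=F(A_c)$, where $c$ is the selected child.
\end{definition}

Part (a) of the next lemma shows that this definition makes sense. Parts (b) and (c) produce the saving in queries.

\begin{lemma}\label{lem:rule}
\leavevmode
\begin{enumerate}[label={\rm(\alph*)}]
\item The selected child is dense.
\item If a child is decisive, then child $3$ is selected.
\item If child $3$ is selected and $A_1$ and $A_2$ are both dense, then child $1$ or child $2$ is decisive.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that if no child claims or defers, then
\begin{equation}\label{eq:quiet}
t^c_3\ge1\quad\text{and}\quad t^c_c=0\qquad\text{for each dense child }c\in\{1,2\}.
\end{equation}
Each such child has $t^c_c\le2$, since otherwise it would claim or defer. Suppose that $t^1_3=0$. Then $t^1_2=4$, so $\lambda_2\ge4$ and $t^2$ is defined. Since $t^2_2\le2$, the report $t^2$ has a $4$ in coordinate $1$ or $3$, where $t^1$ is at most $2$. Thus $t^1$ and $t^2$ cross, a contradiction. The case $t^2_3=0$ is symmetric. Hence $t^c_3\ge1$, and $t^c_c=0$ because $c$ does not defer.

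(a) A claiming child is dense by definition. If a child defers, then $\lambda_3\ge1$ by Lemma~\ref{lem:sound}, so $A_3$ is dense. In the remaining case \eqref{eq:quiet} holds. Some child has level at least $5$ and is therefore dense. If it is child $1$ or $2$, then \eqref{eq:quiet} gives $\lambda_3\ge1$. So $A_3$ is dense in this case too.

(b) This is immediate if the child defers. Otherwise its report is at most $1$ in the first two coordinates and equals $4$ in the third. That report would cross the report $t^{c'}$ of any claiming child $c'$. Hence no child claims.

(c) If a child defers, it is decisive. Otherwise no child claims, because child $3$ is selected. By \eqref{eq:quiet}, $t^1_1=t^2_2=0$. Since $t^1$ and $t^2$ do not cross, either $t^1_2\le1$ or $t^2_1\le1$. Accordingly, child $1$ or child $2$ is decisive.
\end{proof}

\subsection{Computing the Canonical Block}

Algorithm~\ref{alg:select} computes $F(A)$. It visits children in random order, as in the randomized evaluation of game trees \citep{saks}. Each value $g_I(t)$ at a given node is computed at most once, using Lemma~\ref{lem:cheap} with fresh coins.

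\begin{algorithm}[htbp]
\caption{Canonical Block Selection, $\Select(A)$}\label{alg:select}
\begin{algorithmic}[1]
\REQUIRE A dense node $A$ of height $d$ and the pilot estimate $\hat Y$.
\STATE If $d=0$, read all of $A$ and return $A$.
\STATE Compute $g_I(t)$ for all blocks $I\subseteq A$ and all $t\in T(A)$. If some block has an outlying report, read all of the first such block and return it.
\STATE Set $\beta=(5d-4)\delta$ and $P=\{c\in\{1,2\}:\hat m(A_c)>\beta-\delta/2\}$.
\FOR{$c\in P$ in uniformly random order}
\STATE Set $I_c=\Select(A_c)$. Compute $g_{I_c}(t)$ at $A$ for all $t$, and obtain $t^c$.
\STATE If $c$ is decisive, return $\Select(A_3)$.
\ENDFOR
\STATE If some $c\in P$ claims, return $I_c$ for the smallest such $c$. Otherwise return $\Select(A_3)$.
\ENSURE The block $F(A)$, all of whose entries have been read.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:alg}
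Assume \eqref{eq:pilot}, and let $A$ be a dense node of height $d$. Then $\Select(A)$ always returns $F(A)$. The expected number of blocks that it reads in full in steps $1$ and $2$, including those read in recursive calls, is at most $(5/2)^d$.
\end{lemma}

\begin{proof}
We use induction on $d$. The case $d=0$ is clear. Step 2 is correct by Lemma~\ref{lem:cheap}(a), and it reads one block in full if it returns. Suppose that it does not return.

If $c\in P$, then $m(A_c)>\beta-\delta=5(d-1)\delta$, so $A_c$ is dense and step 5 obtains the correct $t^c$. If $c\in\{1,2\}\setminus P$, then $m(A_c)\le\beta$, so $c$ has level $0$ and neither claims nor defers. Step 6 is correct by Lemma~\ref{lem:rule}(a) and (b). If step 8 is reached, then no child defers, and that step applies Definition~\ref{def:rule}. In particular, every recursive call is made on a dense node.

It remains to count the calls. If $|P|\le1$, or if child $3$ is not selected, there are at most two. If $|P|=2$ and child $3$ is selected, then one of the first two children is decisive by Lemma~\ref{lem:rule}(c). That child comes first with probability $1/2$, and the other child is then skipped. So the expected number of calls is at most $5/2$. Whether a call is made does not depend on the coins used inside it, and the bound follows by induction.
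\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a valid input $x$, let $f(x)$ be the smallest index of a one in the cells of the block $F([s])$. The algorithm computes the pilot estimate, calls $\Select([s])$, and returns the smallest index of a one in the resulting block.

Condition on any pilot estimate that satisfies \eqref{eq:pilot}. By Lemma~\ref{lem:alg}, the output is $f(x)$, and the blocks read in full account for at most $(5/2)^Ds^2/3^D$ entries in expectation. Every node is visited at most once, and every block has $D$ proper ancestors. Hence at most $125D3^D$ values $g_I(t)$ are computed. By Lemma~\ref{lem:cheap}, the expected number of entries read, divided by $s^2$, is at most
\[
\Big(\frac56\Big)^D+\frac{1500D}{k}+O\Big(D^8\,3^Dk^2\Big(\frac89\Big)^{15D}\Big).
\]
The second term is $O(D(4/5)^D)$. The third is $O(D^8\,0.81^D)$, because $3\cdot(5/4)^2\cdot(8/9)^{15}<0.81$. The sum is therefore $O((5/6)^D)$.

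Each entry costs at most $2N/s^2$ queries. The pilot estimate costs $O(3^{60D}D^5)=O(N3^{-D}D^5)$ queries. The conditional expected cost is thus at most $KN(5/6)^D$, for an absolute constant $K$.

Finally, abort if the cost would exceed $10KN(5/6)^D$, or if a step is undefined. The latter can happen only when \eqref{eq:pilot} fails. By Markov's inequality, the truncated algorithm returns $f(x)$ with probability at least $(9/10)^2>2/3$. Since $\log_3(6/5)/61>1/400$, its worst-case cost is $O(N^{1-1/400})$.
\end{proof}

\section{Applications}

\subsection{Verifiable Search}

The completeness reduction of \cite{gips} carries Theorem~\ref{thm:main} to other problems. We include the short argument, which fixes coin tosses in the manner of \cite{adleman} and \cite{newman}.

\begin{corollary}\label{cor:search}
Consider a search problem on $n$-bit inputs, possibly with a promise. Suppose that a randomized algorithm finds a solution with probability at least $2/3$ using $q$ queries, and that any proposed solution can be checked deterministically with $r$ queries. Then the problem has a pseudodeterministic algorithm that makes $O\big((q+r)n^{1-1/400}\big)$ queries.
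\end{corollary}

\begin{proof}
Draw $N=13n$ independent coin sequences. By Hoeffding's inequality, fewer than half of them succeed on a given valid input with probability at most $e^{-N/18}<2^{-n}$. We can therefore fix the sequences so that at least half succeed on every valid input. Let $x_i$ indicate that the $i$th sequence succeeds. Then $x$ is a valid input of FIND1, and each of its bits can be computed with $q+r$ queries. Apply Theorem~\ref{thm:main} and return the solution produced by the selected sequence.
\end{proof}

Thus a linear lower bound like that of \cite{agl} is impossible for any problem with $q+r=n^{o(1)}$.

\subsection{Falsified Clauses}

Fix a CNF formula of constant width in $n$ variables such that every assignment falsifies at least a constant fraction of the clauses. A random CNF of fixed width and sufficiently large constant clause density has this property with high probability, by a Chernoff bound and a union bound over assignments. Given an assignment, a falsified clause can be found by sampling and then checked, with $q+r=O(1)$. Corollary~\ref{cor:search} therefore finds a canonical falsified clause with $O(n^{1-1/400})$ queries. In particular, the square-root lower bound of \cite{gips} for these random formulas cannot be raised to $n^{1-o(1)}$.

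\section{Discussion}

We have shown that the pseudodeterministic query complexity of FIND1 is polynomially smaller than its deterministic query complexity. The construction is consistent with the linear lower bound for approximate counting, because a report may seriously underestimate a density. Such a mistake would spoil an estimate of the number of ones. In FIND1 it can be put to use, since only a nonzero block can make it.

The true exponent remains open. It lies between $1/2$ and $1-1/400$, and we have not optimized the parameters in \eqref{eq:par}. Our bound concerns queries only. The tables of Lemma~\ref{lem:tables} can be found by exhaustive search without looking at the input, but we have not constructed them efficiently.

\appendix
\begin{center}
{\large\bf Supplementary Materials}
\end{center}

\section{Proof of Lemma~\ref{lem:tables}}

(a) The left side is convex in $y$, so it suffices to treat $y\in\{0,1\}^s$. Choose all values $\pi_z(i)$ independently and uniformly. Fix $y$ and $n$, and let $\xi_z$ be the difference inside the square. Hoeffding's lemma gives $\E e^{a\xi_z}\le e^{a^2/(8n)}$ for all real $a$. If $Z$ is an independent standard normal variable, then
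\[
\E e^{n\xi_z^2}=\E e^{\sqrt{2n}\,Z\xi_z}\le\E e^{Z^2/4}=\sqrt2 .
\]
Hence $\Pr(\sum_z n\xi_z^2>2s)\le(\sqrt2/e^2)^s$. There are at most $4^s$ pairs $(y,n)$, and $4\sqrt2<e^2$. So some choice of the maps works for all pairs.

(b) Put each row in $R_{z,h}$ independently with probability $\min\{1,k/2^h\}$. Fix $G$ and $H$, which also fixes $h$. The first condition fails with probability at most $e^{-k}$. A binomial variable $X$ satisfies $\Pr(X\ge b)\le2^{-b}$ whenever $b\ge6\E X$ \citep[Theorem 4.4]{mu}. We have $\E|R_{z,h}\cap H|\le4k$ and $\E|R_{z,h}|\le ks/2^h$, with $2^h\le s$. Each of the other two conditions therefore fails with probability at most $2^{-6k}$.

It follows that the seeds fail independently, each with probability at most $e^{-k}+2\cdot2^{-6k}\le2^{-k}$. More than $3s/k$ of them fail with probability at most $2^s2^{-3s}=4^{-s}$. There are at most $3^s$ pairs $(G,H)$, so some choice of the sets works for all pairs. \qed

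\section{Proof of Lemma~\ref{lem:or}}

Let $\varphi(a)=\max\{0,3a-2\}$ and $\psi(a)=\max\{0,3a-2,1-3a\}$. With indices taken modulo $3$, define
\[
M(a_1,a_2,a_3)=\max_i\ \min\{\varphi(a_i),\psi(a_{i+1})\}.
\]
This function maps $[0,1]^3$ to $[0,1]$, preserves rationality, is $3$-Lipschitz for $\|\cdot\|$, and equals OR on $\{0,1\}^3$. Place $u_1,\dots,u_s$ at the leaves of a complete ternary tree of height $E$, and apply $M$ at every internal vertex. Let $\Phi(u)=1$ exactly when the value at the root exceeds $1/\sqrt2$. Then $\Phi$ equals OR on $\{0,1\}^s$. Evaluating the tree on $\hat u$ gives an estimate of every value below the root with error at most $3^{E-1}/(2s)=1/6$.

We show by induction that the value at a vertex of height $e$ can be compared with any irrational $\gamma\in(0,1)$ using at most $(8/3)^e$ leaf comparisons in expectation. This is clear for $e=0$. For $e\ge1$, call a child \emph{low} if its value is below $(1-\gamma)/3$, \emph{high} if its value is above $(2+\gamma)/3$, and \emph{middle} otherwise. The value of the vertex exceeds $\gamma$ exactly when
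\begin{equation}\label{eq:cyc}
\text{for some $i$, child $i$ is high and child $i+1$ is not middle.}
\end{equation}
A child whose estimate is at most $1/2$ is known in advance not to be high. Any other child is known in advance not to be low. One recursive comparison, again with an irrational threshold in $(0,1)$, therefore classifies a child.

Together with this advance knowledge, the classes of some two children always decide \eqref{eq:cyc}. There are four cases.
\begin{itemize}
\item If \eqref{eq:cyc} holds for $i$, take children $i$ and $i+1$.
\item Suppose that \eqref{eq:cyc} fails and some child, say child $1$, is high. Then child $2$ is middle and child $3$ is not high. These two facts refute \eqref{eq:cyc}.
\item If no child is high and one child is known in advance not to be high, take the other two.
\item If no child is high and all are known in advance not to be low, then all are middle. Any two of them refute \eqref{eq:cyc}.
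\end{itemize}
Classify the children in random order, and stop as soon as \eqref{eq:cyc} is decided. With probability at least $1/3$ the last child is not needed, so at most $8/3$ children are classified in expectation. This is the same count as in the standard algorithm for recursive majority \citep[see][]{saks}. The recursive answers are always correct and use fresh coins, which completes the induction. \qed

\section{Proof of Lemma~\ref{lem:test}}

The test examines a subsample of the rows with doubling sample sizes and discards a row once its estimate is too small. This resembles elimination algorithms for bandits \citep{evendar}. The function $v_z$ records the margin by which the test succeeds within a fixed budget.

\paragraph{Construction.}
Put $w=k/\Delta^2$, which is an integer, and $Q=32kJws$. For a row $j$ and an integer $n\ge1$, let
\[
a_z(j,n)=
\begin{cases}
\frac1n\sum_{i=1}^nY_{j,\pi_z(i)}&\text{if }n<s,\\
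\bar Y_j&\text{if }n\ge s.
\end{cases}
\]
A \emph{trial} is a pair $(\theta,h)$, where $\theta=\alpha+(4\ell+2)\Delta$ and $\ell,h\in\{0,\dots,J-1\}$. It uses the sample sizes $S_h=\{w2^h,w2^{h+1},\dots,w2^J\}$, the largest of which exceeds $s$. For $\tau\in[0,\Delta]$, let $n_j$ be the least $n\in S_h$ with $a_z(j,n)<\theta-\tau$, and let $n_j=\infty$ if there is none. The trial \emph{passes with margin} $\tau$ if
\begin{gather}
\sum_{j\in R_{z,h}\cap B}\min\{s,n_j\}\le Q,\quad\text{and}\label{eq:budget}\\
\text{some }j\in R_{z,h}\cap B\text{ has }a_z(j,n)>\theta+\tau\text{ for every }n\in S_h.\label{eq:witness}
\end{gather}
A trial that passes with some margin also passes with every smaller nonnegative margin. Let $\mu_z$ be the supremum of the margins with which some trial passes, or $0$ if there are none. Define
\[
v_z(Y;B,\alpha)=1-\mu_z/\Delta .
\]
The number $\mu_z$ is $0$, $\Delta$, or one of the finitely many numbers $|a_z(j,n)-\theta|$. It is therefore rational.

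\paragraph{Property (a).}
For the largest $n\in S_h$, condition \eqref{eq:witness} requires a row of $B$ with $\bar Y_j>\theta>\alpha$. If $m(B)\le\alpha$, then no trial passes.

\paragraph{Property (b).}
For $0\le\ell\le J$, let $B_\ell=\{j\in B:\bar Y_j\ge\alpha+4\ell\Delta\}$. Since $4J\Delta=\delta/2$, the set $B_J$ is nonempty. Since $|B_0|\le s<2^J$, some $\ell<J$ satisfies $|B_\ell|\le2|B_{\ell+1}|$. Put $G=B_{\ell+1}$, $H=B_\ell$ and $\theta=\alpha+(4\ell+2)\Delta$, and choose $h$ with $2^h\le|G|<2^{h+1}$. Rows of $G$ have mean at least $\theta+2\Delta$, and rows of $B\setminus H$ have mean below $\theta-2\Delta$. We show that the trial $(\theta,h)$ passes with margin $\Delta$ for most seeds.

Say that $z$ \emph{errs} on $(j,n)$ if $|a_z(j,n)-\bar Y_j|\ge\Delta$. No seed errs when $n\ge s$. By Lemma~\ref{lem:tables}(a), the fraction of seeds that err on a given pair is at most $2/(n\Delta^2)$. We discard three sets of seeds.
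\begin{enumerate}
\item Discard the exceptions to Lemma~\ref{lem:tables}(b) for $G$ and $H$. Their fraction is at most $3/k$.
\item Discard the seeds that err on some pair in $G\times S_h$. Their fraction is at most
\[
|G|\sum_{n\in S_h}\frac{2}{n\Delta^2}\le 2^{h+1}\cdot\frac{4}{w2^h\Delta^2}=\frac8k .
\]
\item Let $X_z$ be the sum of $n$ over all pairs $(j,n)\in[s]\times S_h$ on which $z$ errs. At most $J$ sample sizes are below $s$, so the average of $X_z$ is at most $2Js/\Delta^2$. Discard the seeds with $X_z>2Jws$. By Markov's inequality, their fraction is at most $1/k$.
\end{enumerate}
Take any remaining seed, and let $\tau=\Delta$. The set $R_{z,h}$ contains a row of $G$, and this row satisfies \eqref{eq:witness}. For $j\in B\setminus H$, the number $n_j$ is finite, and $z$ errs on $(j,n)$ for every $n\in S_h$ below $n_j$. Because the sample sizes double,
\[
n_j=w2^h+\sum_{n\in S_h,\ n<n_j}n .
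\]
The sum in \eqref{eq:budget} is consequently at most
\[
s\,|R_{z,h}\cap H|+w2^h|R_{z,h}|+X_z\le24ks+6kws+2Jws\le Q .
\]
Thus $\mu_z=\Delta$ and $v_z=0$ for all but at most $12s/k$ seeds.

\paragraph{Property (c).}
Let $\varepsilon=\|Y-Y'\|$. Replacing $Y$ by $Y'$ changes each $a_z(j,n)$ by at most $\varepsilon$. Suppose that a trial passes for $Y$ with margin $\tau\ge\varepsilon$. For $Y'$ and margin $\tau-\varepsilon$, no $n_j$ is larger than before, and the same row satisfies \eqref{eq:witness}. The trial therefore passes again. By symmetry, $\mu_z$ changes by at most $\varepsilon$.

\paragraph{Property (d).}
The number $\tau=(1-\gamma)\Delta$ is irrational, so it differs from $\mu_z$. Hence $v_z>\gamma$ exactly when no trial passes with margin $\tau$.

To check a trial, process the rows of $R_{z,h}\cap B$ in order. In each row, compute the estimates for increasing $n\in S_h$ until one falls below $\theta-\tau$ or the sample sizes run out. The samples are nested, so this reads at most $\min\{s,n_j\}$ entries. A row that is stopped early cannot satisfy \eqref{eq:witness}, and for any other row all the estimates are known. Abandon the trial as soon as the running sum in \eqref{eq:budget} exceeds $Q$. This decides the trial with at most $Q+s$ entries. There are $J^2$ trials, and $J^2(Q+s)=O(k^2sD^7)$. \qed

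\end{document}
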